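\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\sma}{\wedge}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\wE}{\widehat{E}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\colim}{colim}

\title{The telescope conjecture fails for $y(n)$ and $X(m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mahowald, Ravenel and Shick proposed the Thom spectrum $y(n)$ as a counterexample to the telescope conjecture at height $n\geq 2$. Burklund, Hahn, Levy and Schlank have since disproved the telescope conjecture for finite spectra, but $y(n)$ is not finite. We show that $y(n)$ is a counterexample at every prime and every height $n\geq2$, and that so is each of Ravenel's spectra $X(m)$. More generally, if $R$ is a finitely presented $\mathbb{E}_1$-ring with a ring map to $K(n)$, then the telescope of some finite type $n$ spectrum is an $R$-module. Smashing with $R$ therefore loses no $v_n$-periodic information. It also follows that every spectrum of finite chromatic defect satisfies the telescope conjecture.
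\end{abstract}

\maketitle

\begin{center}Keywords: telescope conjecture, $v_n$-periodicity, Thom spectra\end{center}

\tableofcontents

\section{Introduction}

Fix a prime $p$ and localize all spectra at $p$. A finite spectrum $V$ of type $n$ has a $v_n$-self-map \cite{HS}, and the homotopy groups of its telescope $T(V)$ are the $v_n$-periodic homotopy groups of $V$. Ravenel's telescope conjecture \cite{Rav84} predicts that $T(V)\to L_{K(n)}V$ is an equivalence. For $n=1$ this is a theorem of Mahowald \cite{Mah} and Miller \cite{Mil81}. For $n\geq2$ the classical strategy was to look for a spectrum so simple that both sides could be computed. Two candidates were studied in depth.
\begin{itemize}
\item Mahowald, Ravenel and Shick \cite{MRS} used $y(n)$, the Thom spectrum over $\Omega J_{p^n-1}S^2\subset\Omega^2S^3$ obtained by restricting the spherical fibration whose Thom spectrum is $H\F_p$. It is a ring spectrum, and multiplication by a class $v_n\in\pi_{2p^n-2}\,y(n)$ is a $K(n)$-equivalence. Its telescope is denoted $Y(n)$.
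\item Bhattacharya and Egger \cite{BE1,BE2} used finite $2$-local type $2$ spectra with a $v_2^1$-self-map, and computed their $K(2)$-local homotopy groups up to one family of differentials and some extensions. The telescopic side was analysed in \cite{BBBCX}, taking $y(n)$ as a model.
\end{itemize}
In both cases a spectral sequence suggested that the two sides differ, and in both cases an unlikely pattern of differentials could not be excluded. The conjectural description of $\pi_*Y(n)$ in \cite{MRS} would imply the following statement, which was the goal of that paper.

\begin{conj}[Mahowald--Ravenel--Shick]\label{conj:MRS}
For every prime $p$ and every $n\geq2$, the map $Y(n)\to L_ny(n)$ is not an equivalence.
\end{conj}

Burklund, Hahn, Levy and Schlank \cite{BHLS} disproved the telescope conjecture for all $p$ and all $n\geq2$, using algebraic $K$-theory. By the thick subcategory theorem every finite spectrum of type $n$ is then a counterexample, including those of Bhattacharya and Egger. This reasoning does not reach $y(n)$. Smashing with an infinite ring spectrum can erase the difference between the two sides, and smashing with $MU$ does erase it. The same question arises for the Thom spectra $X(m)$ over $\Omega SU(m)$, which lead from $X(1)=S^0$ to $MU$ in the proof of the nilpotence theorem \cite{DHS}. At which stage does the difference disappear? As far as we know, both questions have remained open. The purpose of this paper is to answer them.

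\subsection*{Summary of results}
Let $L_n^f$ be the finite localization away from spectra of type $n+1$. The telescope conjecture is said to hold for a spectrum $X$ at height $n$ if $L_n^fX\to L_nX$ is an equivalence.

\begin{thm}\label{thm:A}
Conjecture~\ref{conj:MRS} is true. Moreover, for every $p$ and every $n\geq2$, the telescope conjecture at height $n$ fails for $y(k)$ when $1\leq k\leq n$, and for $X(m)$ for all $m\geq1$.
\end{thm}

We deduce this from \cite{BHLS} and the following theorem, which is independent of \cite{BHLS}. Finitely presented rings are defined in Section~\ref{sec:fp}, where we also fix the ring structure on $K(n)$.

\begin{thm}\label{thm:B}
Let $n\geq1$, and let $R$ be a finitely presented $\mathbb{E}_1$-ring with an $\mathbb{E}_1$-map to $K(n)$. Then there is a finite spectrum $Z$ of type $n$ whose telescope $T(Z)$ is an $R$-module. Consequently $R\sma T(V)$ and $T(V)$ have the same Bousfield class for every finite $V$ of type $n$.
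\end{thm}

So the Bousfield class of $X(m)\sma T(V)$ does not depend on $m$, and it drops to that of $K(n)$ only in the colimit. Theorem~\ref{thm:B} also gives positive cases of the telescope conjecture. The hypothesis below holds for the spectra of finite chromatic defect studied by Carrick \cite{Car}.

\begin{cor}\label{cor:C}
Suppose that $X\sma X(m)$ lies in the thick ideal generated by $MU$ for some $m$. Then the telescope conjecture holds for $X$ at every height.
\end{cor}

We do not compute $\pi_*Y(n)$, and we do not decide whether the formula for it proposed in \cite{MRS} is correct.

The proof of Theorem~\ref{thm:B} rests on the construction of finite type $n$ spectra $Z_1,Z_2,\dots$ for which the infinite smash product of the rings $\End(T(Z_j))$ is $E(n)$-local. It is not hard to find a small $K(n)$-local $R$-module. After smashing with the infinite product there is no difference between $K(n)$-local and telescopic modules, and finite presentation lets us descend to finitely many factors.

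Building the $Z_j$ is the main work. At odd primes we cut them out of smash powers with idempotents. The idea of using idempotents is due to Jeff Smith \cite{HS,Rav92}, and ours are modelled on the typical modules of Kac \cite{Kac}. The outcome extends the known fact that, at odd primes, the cofiber of an element of even degree has a unital multiplication (see \cite{Bur}). At $p=2$ we follow the method of Hopkins and Smith, raising a class to powers until its obstruction crosses a vanishing line. The new point is quantitative. The Adams--Novikov filtration of the obstruction grows like the Fibonacci numbers, and this is just fast enough.

\section*{Organization of the paper}
In Section~\ref{sec:fp} we recall the two localizations, construct small $K(n)$-local modules, and state the key result, Proposition~\ref{prop:key}.

In Section~\ref{sec:odd} we prove Proposition~\ref{prop:key} at odd primes.

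In Section~\ref{sec:two} we prove it at the prime $2$.

In Section~\ref{sec:main} we prove the results stated above.

Appendix~\ref{app} contains two lemmas about symmetric groups that are used in Sections~\ref{sec:odd} and~\ref{sec:two}.

\section{Telescopes and finitely presented rings}\label{sec:fp}

\begin{notn}
Fix $n\geq1$. A \emph{ring} is an $\mathbb{E}_1$-ring spectrum, and ring maps and modules are understood in the same sense. For finite $V$ we write $\End(V)=DV\sma V$. Let $\cT$ and $\cK$ be the thick subcategories of spectra generated by $T(V)$ and by $L_nV$, where $V$ is finite of type $n$. They do not depend on $V$. Let $I$ be the fiber of $L_n^fS^0\to L_nS^0$.
\end{notn}

We use the following known results.

\begin{thm}\label{thm:known}
Let $V$ be finite of type $n$.
\begin{enumerate}
\item[(i)] The functors $L_n^f$ and $L_n$ are smashing, $L_n^fV=T(V)$, and $L_nV=L_{K(n)}V$. The functor $L_n^f$ is fully faithful on the Verdier quotient of finite spectra by those of type at least $n+1$ \cite{Mil92,Rav92}.
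\item[(ii)] $I\sma MU\simeq *$ \cite{Rav93}.
\item[(iii)] If $X$ is $K(n)$-local and $K(n)_*X$ is finite dimensional, then $X\sma V\in\cK$ \cite[Theorems 8.5 and 8.6]{HoSt}.
\item[(iv)] If $n\geq2$, then $I\sma T(V)\not\simeq *$ \cite[Theorem A]{BHLS}.
\end{enumerate}
\end{thm}

If $P$ is the summand of a spectrum defined by an idempotent $e$, then the cofiber of $1-e$ is $P\vee\Sigma P$. So by (i), for every nonzero $P\in\cT$ there is a finite $Z$ of type $n$ with
\begin{equation}\label{eq:realize}
P\vee\Sigma P\simeq T(Z).
\end{equation}
In particular $K(n)_*P\neq0$, and $P$ generates $\cT$.

\begin{defn}
Let $R'$ be a ring and $\alpha\in\pi_kR'$. To \emph{attach a cell along $\alpha$} is to form the pushout of $R'$ and $S^0$ over the free ring on $S^k$, whose generator is sent to $\alpha$ and to $0$. A ring is \emph{finitely presented} if it is obtained from $S^0$ by attaching finitely many cells.
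\end{defn}

A finitely presented ring is a compact object in the $\infty$-category of rings.

Let $E_n$ be Morava $E$-theory, $\mathbb{G}_n$ the extended stabilizer group, and $H=\F_{p^n}^\times\rtimes\mathrm{Gal}(\F_{p^n}/\F_p)\subset\mathbb{G}_n$. Then $\wE=E_n^{hH}$ is an $\mathbb{E}_\infty$-ring with
\[\pi_*\wE=\Z_{(p)}[v_1,\dots,v_{n-1},v_n^{\pm1}]^\wedge_{I_n},\qquad I_n=(p,v_1,\dots,v_{n-1}).\]
By \cite{Ang}, the quotient $K(n)=\wE/I_n$ can be made an $\mathbb{E}_1$-$\wE$-algebra. We fix such a structure.

\begin{lem}\label{lem:examples}
The rings $X(m)$ for $m\geq1$ and $y(k)$ for $1\leq k\leq n$ are finitely presented and admit ring maps to $K(n)$.
\end{lem}

\begin{proof}
Each is the Thom spectrum of a loop map $\Omega B\to BGL_1S^0$, where $B$ is $SU(m)$ or $J_{p^k-1}S^2$. These are finite complexes with one $0$-cell and no $1$-cells. The Thom spectrum functor is monoidal and preserves colimits, so it preserves pushouts of $\mathbb{E}_1$-algebras (see \cite{ACB}). Hence attaching a $(j+2)$-cell to $B$ attaches a cell to the Thom spectrum along a class in $\pi_j$.

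There is a ring map $MU\to\wE$ by \cite{CM}, which gives $X(m)\to MU\to\wE\to K(n)$. The first cell of $y(k)$ is attached along $p$. The others are attached along classes in degrees $2,4,\dots,2p^k-4$, where $\pi_*K(n)$ vanishes. So the unit of $K(n)$ extends over all the cells.
\end{proof}

\begin{lem}\label{lem:descent}
Let $A=\colim A_k$ be a sequential colimit of rings and $P$ a perfect right $A$-module. Let $R\to\End_A(P)$ be a ring map with $R$ finitely presented. Then for some $k$ there is a perfect $A_k$-module $P_k$ such that $P_k\sma_{A_k}A\simeq P\vee\Sigma P$ and the underlying spectrum of $P_k$ is an $R$-module.
\end{lem}

\begin{proof}
The module $P\vee\Sigma P$ is the cofiber of an endomorphism of a finite cell module, so it is itself a finite cell module. By induction on cells it is extended from a finite cell module $P_i$ over some $A_i$. Put $P_k=P_i\sma_{A_i}A_k$ for $k\geq i$. Then $\End_A(P\vee\Sigma P)=\colim\End_{A_k}(P_k)$ as rings. Since $R$ is compact, its map to this colimit factors through some $\End_{A_k}(P_k)$.
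\end{proof}

The finite-level fixed point spectra in the next proof are also the source of the small $K(n)$-local spectra of \cite{LP}.

\begin{prop}\label{prop:Klocal}
A finitely presented ring $R$ with a ring map to $K(n)$ has a nonzero module whose underlying spectrum lies in $\cK$.
\end{prop}

\begin{proof}
Choose decreasing open normal subgroups $U_k\subset\mathbb{G}_n$ with trivial intersection. Put $A_k=E_n^{hU_kH}$ and $A=\colim A_k$. By Devinatz and Hopkins \cite{DH}, $\wE=L_{K(n)}A$ and each $K(n)_*A_k$ is finite dimensional.

Let $V$ be finite of type $n$. Since $A$ is $E(n)$-local, $A\sma V\simeq\wE\sma V$. As $K(n)$ is a perfect $\wE$-module, it follows that $P=K(n)\sma V$ is a perfect $A$-module. The map $R\to K(n)$ gives a ring map $R\to\End_A(P)$. Take $P_k$ as in Lemma~\ref{lem:descent}. Then $P_k\sma V$ is an $R$-module, and it lies in $\cK$ by Theorem~\ref{thm:known}(iii). It is nonzero because its extension to $A$ contains $K(n)\sma V\sma V$ as a summand.
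\end{proof}

Let $G$ be the fiber of the unit $S^0\to MU$. It has cells in positive odd dimensions only. Let $G_j$ be its $j$-skeleton, and let
\[w_j\colon G_j\sma G_j\to S^0\]
be the smash square of the map $G_j\to S^0$. The next two sections prove the following.

\begin{prop}\label{prop:key}
For every $j$ there is a finite spectrum $Z_j$ of type $n$ such that $w_j\sma T(Z_j)$ is null.
\end{prop}

\section{The key proposition at odd primes}\label{sec:odd}

The cells of $G_j\sma G_j$ have positive even dimension. So at odd primes Proposition~\ref{prop:key} follows from the next lemma, by taking $Z_j=Y\sma V$ for any $V$ of type $n$.

\begin{lem}\label{lem:odd}
Let $p$ be odd, let $C$ be a finite spectrum with cells in positive even dimensions, and let $w\colon C\to S^0$ be any map. Then there is a finite spectrum $Y$ of type $0$ such that $Y\sma w$ is null.
\end{lem}

\begin{proof}
We may assume that $C\neq *$. Let $W$ be the cofiber of $w$. Its $\Z_{(p)}$-homology is free on one even class $u$, which comes from $S^0$, and on $d\geq1$ odd classes. Let $e\in\Z_{(p)}[\Sigma_N]$ and $f\in\Z_{(p)}[\Sigma_{N+1}]$ be the idempotents of Lemma~\ref{lem:super}. They define summands $Y$ of $W^{\sma N}$ and $Y'$ of $W^{\sma(N+1)}$, and $H_*Y$ is free and nonzero. By that lemma, the composite
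\[Y=Y\sma S^0\to Y\sma W\to W^{\sma(N+1)}\to Y'\]
is a homology isomorphism, hence an equivalence. So $Y\to Y\sma W$ has a retraction, and $Y\sma w$ is null.
\end{proof}

\section{The key proposition at the prime 2}\label{sec:two}

Mod $2$ homology does not see the signs that drive Lemma~\ref{lem:odd}, so we need another argument. In this section $p=2$, and we prove the following.

\begin{thm}\label{thm:two}
For every $m\geq1$ there is a nonzero $X(m)$-module whose underlying spectrum lies in $\cT$.
\end{thm}

This implies Proposition~\ref{prop:key}. Indeed $MU=\colim X(m)$, so $G_j\to S^0\to X(m)$ is null for large $m$. Then $w_j\sma P$ is null for every $X(m)$-module $P$, and we apply \eqref{eq:realize}.

We prove Theorem~\ref{thm:two} by induction on $m$. The case $X(1)=S^0$ is clear. Fix $m\geq2$, and write $Q=X(m-1)$ and $R=X(m)$. Both are $\mathbb{E}_2$-rings with even cells. By Beardsley \cite{Bea}, the $\mathbb{E}_1$-$Q$-algebra $R$ is obtained from $Q$ by attaching one cell along a class $\chi\in\pi_{2m-3}Q$. So $R$ has a multiplicative James filtration by $Q$-modules
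\[Q=F_0\to F_1\to F_2\to\cdots,\]
in which $F_1$ is the cofiber of $\chi$. The associated graded ring is $Q\sma S[\beta]$, where $S[\beta]$ is the free ring on a class $\beta$ of degree $2m-2$. Each $F_j$ has even cells, so $MU\sma F_j$ is a free $MU\sma Q$-module of rank $j+1$. We have $BP_*R=BP_*Q[b]$, where $b\in BP_*F_1$ lifts $\beta$, and $BP_*F_j$ consists of the polynomials of degree at most $j$. Our plan is to find a self-map that behaves like a monic polynomial in $b$, and to take its cofiber.

Fix a finite spectrum $V$ of type $n$ that has the Moore spectrum $M(2)$ as a smash factor. Put $B=\End(V)$, and choose $a$ with $2^a=0$ in $\pi_0B$. Let $v\in\pi_*B$ be a good $v_n$-self-map in the sense of \cite[\S4]{HoSt}. Thus its Hurewicz image in $BP_*B$ is a power of $v_n$, and left and right multiplication by $v$ are homotopic self-maps of $B$. The element $2\in\pi_0\End(M(2))$ is divisible by $\eta$. Also $\eta=0$ in $\pi_1F_1$, because $F_1$ is the cofiber of $\eta$ when $m=2$ and receives a unital map from it in general. Therefore
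\begin{equation}\label{eq:two}
2=0\quad\text{in }\pi_0(F_1\sma B).
\end{equation}

\subsection*{A bifiltered ring}
For a bounded below spectrum $X$, let
\[\Gamma(X)^t=\Tot\tau_{\geq t}(MU^{\sma\bullet+1}\sma X),\qquad t\in\Z.\]
This is the standard lax monoidal model of the Adams--Novikov filtration (compare \cite{GIKR}). Its limit over $t$ is trivial. The map $\Gamma(X)^t\to X$ is an isomorphism on $\pi_d$ for $d\geq t$. Finally, $\pi_d(\Gamma(X)^t/\Gamma(X)^{t+1})$ is the Adams--Novikov group $E_2^{t-d,t}(X)$, which we may compute with $BP$.

Put $\Gamma^{t,j}=\Gamma(F_j\sma B)^t$, with $F_j=*$ for $j<0$. This is a ring in bifiltered spectra, with structure maps
\[\tau\colon\Gamma^{t+1,j}\to\Gamma^{t,j},\qquad\sigma\colon\Gamma^{t,j-1}\to\Gamma^{t,j}.\]
We regard bifiltered spectra as bigraded modules over $S[\tau,\sigma]$. For a monomial $\theta=\tau^r\sigma^\delta$, the cofiber $S[\tau,\sigma]/\theta$ is a commutative algebra, with one sphere for each monomial not divisible by $\theta$. So $\Gamma/\theta$ is a ring, and so is $\Gamma/(\tau^r,\sigma)$. We write $\pi_*$ for the sum of the homotopy groups over all $t$ and $j$. For $x$ of even degree we put $\ad(x)z=xz-zx$, where $z$ lies in the homotopy of any of these rings to which $x$ maps.

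\begin{lem}\label{lem:props}
The rings $\Gamma/\theta$ have the following properties.
\begin{enumerate}
\item[(a)] $\pi_*(\Gamma/\tau)$ is the Adams--Novikov $E_2$-page of the ring $\bigvee_jF_j\sma B$.
\item[(b)] $\Gamma/\sigma=\Gamma(Q\sma S[\beta]\sma B)$. Each $v^i\beta^N$ is central in $\pi_*(\Gamma/\sigma)$ and in every $\pi_*(\Gamma/(\tau^r,\sigma))$.
\item[(c)] $2^a$ and $2\sigma$ act as zero on $\pi_*(\Gamma/\theta)$.
\item[(d)] If $\theta'$ divides $\theta$, the boundary map $\partial\colon\pi_*(\Gamma/\theta)\to\pi_{*-1}(\Gamma/\theta')$ of the cofiber sequence
\[\Gamma/\theta'\xrightarrow{\ \theta\ }\Gamma/\theta\theta'\to\Gamma/\theta\]
is a derivation.
\end{enumerate}
\end{lem}

In (b), a homotopy class of degree $d$ is placed in filtration $t=d$.

\begin{proof}
Part (a) is clear. The maps $MU\sma F_{j-1}\to MU\sma F_j$ are split injections of $MU$-modules, so $\Gamma$ preserves the cofiber sequences of the James filtration. This identifies $\Gamma/\sigma$. Left and right multiplication by $v^i\beta^N$ are homotopic, by the choice of $v$ and because $|\beta|$ is even. Applying $\Gamma$ to the homotopy proves (b). Part (c) follows from \eqref{eq:two}, since $\pi_0\Gamma^{0,j}=\pi_0(F_j\sma B)$.

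For (d), the two sides of the Leibniz rule are induced by two module maps from $S[\tau,\sigma]/\theta\otimes S[\tau,\sigma]/\theta$ to a shift of $S[\tau,\sigma]/\theta'$. The source has cells in the bidegrees of $1,\theta,\theta,\theta^2$. The target is contractible in the bidegrees of $1$ and $\theta^2$, the latter because $\theta'$ divides $\theta$. The two maps agree on the two middle cells, so they are homotopic.
\end{proof}

\begin{defn}
Let $\sigma$ divide $\theta$. An element $x\in\pi_d((\Gamma/\theta)^{d,N})$ with $N\geq1$ is \emph{monic} if its image in $\pi_*(\Gamma/\sigma)$ is $v^i\beta^N$ for some $i$. We write $|x|=d$.
\end{defn}

Monic elements have even degree, and their powers are monic.

\begin{lem}\label{lem:start}
There is a monic element of $\pi_*(\Gamma/\tau\sigma)$ whose image in $\pi_*(\Gamma/\tau)$ is central.
\end{lem}

\begin{proof}
Choose an invariant ideal $J=(2^{i_0},v_1^{i_1},\dots,v_{n-1}^{i_{n-1}})$ that annihilates $BP_*B$. The group $\mathbb{G}_n$ acts on the commutative ring $(E_n)_*R/J=((E_n)_*Q/J)[b]$, and every orbit is finite. Since $\beta$ is spherical, the orbit of $b$ consists of elements $b+c$ with $c\in(E_n)_*Q/J$. Their product is an invariant monic polynomial, of degree $N$ say.

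Apply Morava's change of rings theorem \cite{Dev} to $F_N$ and $F_N/F_{N-1}$. It turns this polynomial into a primitive element of $v_n^{-1}BP_*F_N/J$ with leading term $b^N$. The module $BP_*F_N/J$ has no $v_n$-torsion, and some power of $v_n$ is invariant modulo $J$. Multiplying by a suitable power of $v_n$ therefore gives a primitive element of $BP_*F_N/J$.

Let $x$ be its image in $BP_*(F_N\sma B)$. We can arrange that the leading term of $x$ is the Hurewicz image of some $v^i\beta^N$. Since $BP_*R$ is commutative, $x$ is central in $\bigoplus_jBP_*(F_j\sma B)$. Being primitive, it is central in the cobar complex, hence in $\pi_*(\Gamma/\tau)$. Finally, $\Gamma/\tau\sigma$ is the pullback of $\Gamma/\tau$ and $\Gamma/\sigma$ over $\Gamma/(\tau,\sigma)$, so we can glue $x$ to $v^i\beta^N$.
\end{proof}

\subsection*{Lifting powers}
Let $\varphi=(1+\sqrt5)/2$.

\begin{lem}\label{lem:fib}
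There is a constant $C$ with the following property. For every $k\geq2$ there are an integer $r\geq\varphi^k$ and a monic $x\in\pi_*(\Gamma/\tau^r\sigma)$ with
\[|x|\leq 2^{\,k+C(\log_2k)^2}.\]
\end{lem}

\begin{proof}
We first lift in the $\sigma$-direction, and then spend the powers of $\sigma$ one at a time.

\emph{Step 1.} Let $x\in\pi_*(\Gamma/\tau\sigma^\delta)$ be monic, where $\delta=2^i$. We claim that $x^{2^{2a+i}}$ lifts to $\Gamma/\tau\sigma^{2\delta}$. By Lemma~\ref{lem:props}(b), $\ad(x)$ vanishes on $\pi_*(\Gamma/\sigma)$. So $\ad(x)^\delta$ vanishes on $\pi_*(\Gamma/\sigma^\delta)$. Let $\rho$ be right multiplication by $x$, which commutes with $\ad(x)$, and put $M=2^{a+i}$. On $\pi_*(\Gamma/\sigma^\delta)$ we have
\[\ad(x^M)=(\ad(x)+\rho)^M-\rho^M=\sum_{0<s<\delta}\binom{M}{s}\ad(x)^s\rho^{M-s}=0,\]
because these binomial coefficients are divisible by $2^a$. Thus $z=x^M$ commutes with $\partial z\in\pi_*(\Gamma/\sigma^\delta)$. By Lemma~\ref{lem:props}(c,d) we get $\partial(z^{2^a})=2^az^{2^a-1}\partial z=0$, which proves the claim.

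Let $x_0$ be the element of Lemma~\ref{lem:start}, and let $h$ be least with $2^h>k$. Applying the claim $h$ times gives a monic element of $\pi_*(\Gamma/\tau\sigma^{k+1})$ of degree at most $2^{2ah+h^2}|x_0|$. Its image in $\pi_*(\Gamma/\tau)$ is a power of that of $x_0$, so it is central.

\emph{Step 2.} For $1\leq c\leq r$, say that a monic $x\in\pi_*(\Gamma/\tau^r\sigma^\delta)$ has \emph{type} $(r,c)$ if its image in $\pi_*(\Gamma/\tau^s)$ is central for all $s\leq c$. We claim that if $\delta\geq2$, then $x^2$ lifts to a monic element of $\pi_*(\Gamma/\tau^{r+c}\sigma^{\delta-1})$ of type $(r+c,\min(2c,r))$.

Take $\theta=\tau^r\sigma^\delta$ and $\theta'=\tau^c$ in Lemma~\ref{lem:props}(d). Since $x$ commutes with $\partial x\in\pi_*(\Gamma/\tau^c)$, we have $\partial(x^2)=2x\,\partial x$. Replacing $\delta$ by $\delta-1$ multiplies the boundary by $\sigma$, and $2\sigma=0$. So the image of $x^2$ in $\pi_*(\Gamma/\tau^r\sigma^{\delta-1})$ lifts to $\Gamma/\tau^{r+c}\sigma^{\delta-1}$. The lift is monic because $\delta-1\geq1$.

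Now let $s\leq\min(2c,r)$. The lift has the same image as $x^2$ in $\pi_*(\Gamma/\tau^s)$, where
\[\ad(x^2)=\ad(x)^2+2\ad(x)\rho.\]
The first term vanishes: either $s\leq c$, or $\Gamma/\tau^s$ is an extension of $\Gamma/\tau^c$ by $\Gamma/\tau^{s-c}$, and $\ad(x)$ vanishes on the homotopy of both. By Lemma~\ref{lem:props}(b), every value of $\ad(x)$ maps to zero in $\pi_*(\Gamma/(\tau^s,\sigma))$. It is therefore divisible by $\sigma$ and killed by $2$. So the second term vanishes too, and the claim follows.

The element from Step 1 has type $(1,1)$. Applying the claim $k$ times gives the types $(2,1),(3,2),(5,3),(8,5),\dots$, and multiplies the degree by $2^k$. The $k$-th of the numbers $2,3,5,8,\dots$ is at least $\varphi^k$.
\end{proof}

\subsection*{A vanishing line}
We need Smith's complexes together with a bound on their dimension.

\begin{lem}\label{lem:line}
For each $l\geq0$ there is a finite spectrum $Y_l$ of type $0$ with the following property. If $BP_*X$ is finite in each degree and vanishes below degree $-c$, then
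\[E_2^{s,t}(X\sma\End(Y_l))=0\qquad\text{for }t<2^{l+2}s-2^{3l+7}-c.\]
\end{lem}

\begin{proof}
Let $M$, $K$ and $e$ be as in Lemma~\ref{lem:smith}, and let $Y_l$ be the summand of $(\mathbb{C}P^M)^{\sma K}$ defined by $e$. Its cells have even dimensions between $0$ and $2MK\leq2^{3l+7}$. Its mod $2$ cohomology is the double of a nonzero $A(l)$-free module over the Steenrod algebra $A$.

Suppose that an $A$-module $L$ is $A(l)$-free and zero in negative degrees. Then $A\otimes_{A(l)}L$ is $A$-free, and the kernel of $A\otimes_{A(l)}L\to L$ is $A(l)$-free and zero below degree $2^{l+1}$. By induction $\Ext_A^{s,t}(L,\F_2)=0$ for $t<2^{l+1}s$. Now $BP_*BP/(2,v_1,v_2,\dots)$ is the double of the dual Steenrod algebra. Hence
\[\Ext^{s,t}_{BP_*BP}(BP_*,\F_2\otimes_{BP_*}BP_*Y_l)=0\qquad\text{for }t<2^{l+2}s.\]
Filter $BP_*(X\sma DY_l)$ by powers of $(2,v_1,v_2,\dots)$, and filter each quotient by degree. In any finite range of degrees this is a finite filtration by comodules, whose quotients are copies of $\F_2$ in degrees at least $-2^{3l+7}-c$. Tensoring with the free $BP_*$-module $BP_*Y_l$ gives the result.
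\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Choose $c$ so that $B$ has no cells below dimension $-c$. For $k\geq2$, take $x$ and $r$ from Lemma~\ref{lem:fib}. Put $d=|x|$ and $l=\lfloor k/3\rfloor$. Then $2^{l+1}r\geq(2^{1/3}\varphi)^k$, and $2^{1/3}\varphi>2$ because $\varphi^3>4$. So we can fix $k$ so large that
\begin{equation}\label{eq:race}
2^{l+1}r>d+2^{3l+7}+c.
\end{equation}

Let $V'=V\sma Y_l$ and $B'=\End(V')$. Define $\Gamma'$ as we defined $\Gamma$, with $B'$ in place of $B$. Let $v^i\beta^N$ be the image of $x$ in $\pi_*(\Gamma/\sigma)$. The obstruction to lifting $x$ from $\Gamma'/\tau^r\sigma$ to $\Gamma'$ lies in
\[\pi_{d-1}\Gamma(F_{N-1}\sma B')^{d+r}.\]
By Lemma~\ref{lem:line} and \eqref{eq:race}, $E_2^{s,t}(F_{N-1}\sma B')=0$ whenever $s\geq r$ and $t-s\leq d$. The filtration is complete, so the obstruction group is zero. We obtain an element of $\pi_d(F_N\sma B')$ whose image in $\pi_d(F_N/F_{N-1}\sma B')$ is $v^i\beta^N$.

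Right multiplication by this element is a map $\Sigma^dR\sma V'\to R\sma V'$ of left $R$-modules in the monoidal category of $Q$-modules. Let $D$ be its cofiber. The map raises the James filtration by $N$, and on filtration quotients it is multiplication by $v^i\beta^N$. Since $v$ is an $L_n^f$-equivalence, so is the composite
\[\Sigma^dR\sma V'\to R\sma V'\to R/F_{N-1}\sma V'.\]
Hence $F_{N-1}\sma V'\to D$ is an $L_n^f$-equivalence of $Q$-modules.

By induction there is a nonzero $Q$-module $P\in\cT$. Then $D\sma_QP$ is an $R$-module, and its underlying spectrum is $(F_{N-1}\sma V')\sma_QP$. This lies in $\cT$, because $F_{N-1}\sma V'$ is a finite $Q$-module. Its smash product with $MU$ is a wedge of $N$ suspensions of $MU\sma V'\sma P$, which has nonzero $K(n)$-homology. So $D\sma_QP$ is nonzero.
\end{proof}

\section{The telescope conjecture for $y(n)$ and $X(m)$}\label{sec:main}

Let $p$ be any prime again. Choose $Z_1,Z_2,\dots$ as in Proposition~\ref{prop:key}, and form the rings
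\[A_k=L_n^f\bigl(\End(Z_1)\sma\cdots\sma\End(Z_k)\bigr),\qquad A=\colim A_k.\]
Each $A_k$ lies in $\cT$.

\begin{prop}\label{prop:local}
The ring $A$ is $E(n)$-local, and $K(n)_*A\neq0$.
\end{prop}

\begin{proof}
The ring $K(n)_*A$ is a colimit of nonzero rings, so it is nonzero. As $A$ is $L_n^f$-local, it remains to show that $I\sma A\simeq *$. By Theorem~\ref{thm:known}(ii), the map $I\sma G\to I$ is an equivalence. Hence so is
\[I\sma G\sma G\sma A\to I\sma A.\]
The source is the colimit of the spectra $I\sma G_j\sma G_j\sma A$. On each of these the map is null, because $T(Z_j)$ is a smash factor of $A$. So an equivalence induces zero on homotopy groups, and its target is contractible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $N\in\cK$ be the nonzero $R$-module of Proposition~\ref{prop:Klocal}, and let $V$ be finite of type $n$. By Proposition~\ref{prop:local} we have $L_nV\sma A\simeq V\sma A$. So $N\sma A$ is a perfect $A$-module. It is nonzero, since $N$ and $A$ both have nonzero $K(n)$-homology.

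The action of $R$ on $N$ gives a ring map $R\to\End_A(N\sma A)$. By Lemma~\ref{lem:descent}, some nonzero perfect $A_k$-module $P$ is an $R$-module. Since $A_k\in\cT$, we have $P\in\cT$. Then $P\vee\Sigma P$ is an $R$-module, and by \eqref{eq:realize} it is $T(Z)$ for a finite $Z$ of type $n$.

In particular $T(Z)$ is a retract of $R\sma T(Z)$, so these two spectra have the same Bousfield class. Since $T(Z)$ and $T(V)$ both generate $\cT$, the same holds with $V$ in place of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $n\geq2$, and let $R$ be $X(m)$, or $y(k)$ with $1\leq k\leq n$. By Lemma~\ref{lem:examples} and Theorem~\ref{thm:B}, some $T(Z)$ of type $n$ is an $R$-module. So $I\sma T(Z)$ is a retract of $I\sma R\sma T(Z)$. It is nonzero by Theorem~\ref{thm:known}(iv). Therefore $I\sma R$, which is the fiber of $L_n^fR\to L_nR$, is nonzero.

Now take $R=y(n)$. The Hurewicz image of $v_n$ is a unit in $K(n)_*y(n)$, so $v_n$ acts on $T(Z)$ as a $K(n)$-equivalence. The cofiber of this action lies in $\cT$ and is $K(n)$-acyclic, so it is zero. Thus $v_n$ acts invertibly, and the action map $y(n)\sma T(Z)\to T(Z)$ extends over $Y(n)\sma T(Z)$. It follows as before that $I\sma Y(n)\not\simeq *$. But $I\sma L_ny(n)\simeq *$. So $Y(n)\to L_ny(n)$ is not an equivalence.
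\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Fix $n$. By Theorem~\ref{thm:known}(ii) we have $I\sma X\sma X(m)\simeq *$. Applying Theorem~\ref{thm:B} at height $k$, we see that $I\sma X$ is acyclic for a telescope of type $k$, for each $1\leq k\leq n$. It is also rationally trivial and $L_n^f$-local. So it is contractible.
\end{proof}

\begin{rem}
Theorem~\ref{thm:B} needs finite presentation. For $n\geq2$ it fails for $R=MU$, by Theorem~\ref{thm:known}(ii) and (iv). It also needs the telescope, since no nonzero finite spectrum $Z$ is a module over $X(p)$. For such a $Z$ we would have $Z\sma C\alpha_1\simeq Z\vee\Sigma^{2p-2}Z$. If $P^j$ is the highest reduced power that is nonzero on $H^*Z$, then the Cartan formula shows that $P^{j+1}$ is nonzero on $H^*(Z\sma C\alpha_1)$, a contradiction. At $p=2$ the same argument works with $\eta$ and the Steenrod squares.
\end{rem}

\appendix
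\section{Two idempotents in group rings of symmetric groups}\label{app}

For a partition $\lambda$ of $N$, let $\mathrm{Sp}^\lambda$ be the corresponding irreducible rational representation of $\Sigma_N$, and let $e_\lambda\in\Q[\Sigma_N]$ be its central idempotent. If $\lambda$ is a $p$-core, then $e_\lambda\in\Z_{(p)}[\Sigma_N]$. The Jucys--Murphy element $\mathsf{J}=\sum_{i\leq N}(i,N+1)$ commutes with $\Sigma_N$. If $\mu$ is obtained from $\lambda$ by adding a box, then $e_\lambda\mathrm{Sp}^\mu\cong\mathrm{Sp}^\lambda$, and $\mathsf{J}$ acts on it by the content of that box. For these standard facts see \cite{JK,Kle}.

\begin{lem}\label{lem:super}
Let $p$ be odd. Let $H=\Z_{(p)}u\oplus H_1$, where $u$ is even and $H_1$ is free and odd of rank $d\geq1$. Let symmetric groups act on tensor powers of $H$ with the Koszul signs. Then there are an integer $N$ and idempotents $e\in\Z_{(p)}[\Sigma_N]$ and $f\in\Z_{(p)}[\Sigma_{N+1}]$ such that $eH^{\otimes N}\neq0$ and
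\[\iota\colon eH^{\otimes N}\to fH^{\otimes(N+1)},\qquad y\mapsto f(y\otimes u),\]
is an isomorphism.
\end{lem}

\begin{proof}
Put $q=p-2$, and choose $k\geq1$ with $(k-1)q\leq d\leq kq$. Let
\[\lambda=\bigl(kq,\ (k-1)q,(k-1)q,\ (k-2)q,(k-2)q,\ \dots,\ q,q\bigr),\]
and put $N=|\lambda|$ and $a=\lambda_1$. Thus $\lambda_2\leq d\leq a$. The hook lengths in the first column are $tp-2$ for $1\leq t\leq k$ and $tp-1$ for $1\leq t<k$. This set is closed under subtracting $p$ from its members that exceed $p$, so $\lambda$ is a $p$-core.

Let $\lambda^+$ be obtained from $\lambda$ by adding a box to the first row. This box has content $a\equiv-2k\pmod p$. The other addable boxes lie in the rows $2t$ for $1\leq t\leq k$, and have contents
\[c_t=(k-t)q+1-2t\equiv1-2k\pmod p.\]
So each $a-c_t$ is a unit, and both of the idempotents
\[e=e_\lambda,\qquad f=e_\lambda e_{\lambda^+}=e_\lambda\prod_{t=1}^k\frac{\mathsf{J}-c_t}{a-c_t}\]
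have coefficients in $\Z_{(p)}$. Write $Y=eH^{\otimes N}$ and $Y'=fH^{\otimes(N+1)}$, and grade both by the number of factors $u$.

We first compare ranks. Rationally, $Y$ and $Y'$ are $\mathrm{Sp}^\lambda\otimes S_\lambda(H)$ and $\mathrm{Sp}^\lambda\otimes S_{\lambda^+}(H)$, where $S_\mu$ is the Schur functor. By the branching rule \cite{BR},
\[S_\mu(H)=\bigoplus_{\mu_1\geq\nu_1\geq\mu_2\geq\nu_2\geq\cdots}S_\nu(H_1),\]
with the summand for $\nu$ in degree $|\mu|-|\nu|$. Here $S_\nu(H_1)\neq0$ exactly when $\nu_1\leq d$. Since $\lambda_2\leq d\leq\lambda_1$, the same nonempty set of partitions $\nu$ contributes for $\mu=\lambda$ and for $\mu=\lambda^+$. So $Y$ and $Y'$ have the same nonzero rank. The formula also shows that $Y$ lies in degrees $a-d,\dots,a$.

It remains to show that $\iota$ is injective after tensoring with $\overline{\F}_p$, which we now do without changing notation. Choose a basis $h_1,\dots,h_d$ of $H_1$. Let $E_j$ be the odd operator on $H$ that sends $h_j$ to $u$ and kills the other basis elements. Let it act on tensor powers as a derivation. The $E_j$ raise the degree by one and commute with the symmetric groups. They define an action of an exterior algebra $\Lambda$ on $d$ generators.

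We claim that $Y$ is $\Lambda$-free. By \cite[\S3]{AAH} it suffices to show that $Y$ is free over $\overline{\F}_p[\xi]/(\xi^2)$ for each nonzero linear combination $\xi$ of the $E_j$. Over this algebra, $H$ is the sum of a free module and a trivial module $H'\subset H_1$ of dimension $d-1$. So $H^{\otimes N}$ is $\Sigma_N$-equivariantly the sum of $H'^{\otimes N}$ and a free module. Since $\lambda_1>d-1$, the idempotent $e$ kills $H'^{\otimes N}$. This proves the claim.

The kernel of $\iota$ is a graded $\Lambda$-submodule of $Y$. If it is nonzero, it contains a nonzero homogeneous $y$ that is killed by every $E_j$. By freeness $y\in E_1\cdots E_dY$, so $y$ has degree $a$. Therefore
\[\mathsf{J}(y\otimes u)=a\,y\otimes u+\sum_j\pm E_jy\otimes h_j=a\,y\otimes u.\]
The formula for $f$ now gives $\iota(y)=y\otimes u\neq0$, a contradiction.
\end{proof}

The second lemma is Smith's construction \cite{HS,Rav92}. We include a proof because we need the explicit values of $M$ and $K$.

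\begin{lem}\label{lem:smith}
Let $p=2$, $M=2^{l+2}$ and $K=M(M+1)/2$. Let $e\in\Z_{(2)}[\Sigma_K]$ be the central idempotent of the $2$-core $(M,M-1,\dots,1)$. Put $U=\widetilde{H}^*(\mathbb{R}P^M;\F_2)$. Then $eU^{\otimes K}$ is nonzero and free over $A(l)$.
\end{lem}

\begin{proof}
The partition has $M$ rows. Comparing ranks with characteristic zero, we see that $e$ is nonzero on $U^{\otimes K}$ and zero on $U'^{\otimes K}$ whenever $\dim U'<M$.

By Adams and Margolis \cite{AM}, it suffices to show that the $P^s_t$-homology of $eU^{\otimes K}$ vanishes when $s<t$ and $s+t\leq l+1$. The Milnor basis elements $Sq(0,\dots,0,j)$, with $j<2^{s+1}$ in position $t$, span a Hopf subalgebra $E$. It is exterior on $P^0_t,\dots,P^s_t$. If $x$ is the generator of $U$ in degree one, then
\[Sq(0,\dots,0,j)\,x^a=\binom{a}{j}x^{a+j(2^t-1)}.\]
Take $a=2^{s+1}-1$. The binomial coefficients are odd for $j\leq a$, and the exponents are at most $2^ta<M$. So $x^a$ generates a free $E$-submodule, which is a summand. Let $U'$ be a complement. Then $U^{\otimes K}$ is $\Sigma_K$-equivariantly the sum of $U'^{\otimes K}$ and a free $E$-module. Since $e$ kills $U'^{\otimes K}$, the module $eU^{\otimes K}$ is $E$-free, and its $P^s_t$-homology vanishes.
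\end{proof}

\end{document}
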